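# Discontinuous radial multipliers in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Hörmander–Mikhlin criterion for Schur multipliers whose symbols are singular along a curved hypersurface. It answers, in dimension two, three questions of M. de la Salle. In its simplest form it says that $m(|\xi|^2-1)$ is a completely bounded Fourier multiplier on $L_p(\mathbf R^2)$ for $\frac43\le p\le4$ whenever $m$ is even, bounded, supported in $[-\frac12,\frac12]$ and
$$|m^{(k)}(\tau)|\lesssim \frac{1}{|\tau|^{k}\log(1/|\tau|)}\qquad(1\le k\le 9).$$
This includes $\sin\log\log(1/|\tau|)$ near $0$, so radial $L_p$-multipliers need not be continuous away from the origin. The same holds for zonal Schur multipliers on the sphere $\mathbf S^2$. For symbols built from finitely many dyadic profiles, the full criterion is necessary and sufficient for boundedness on $L_4(\mathbf R^2)$.

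## Introduction

A Fourier multiplier on $L_p$ may jump across a line. By Fefferman's theorem [F], it may not jump across a circle unless $p=2$. The Carleson–Sjölin theorem [CSj] allows the Hölder singularities $(1-|\xi|^2)_+^\varepsilon$ in the plane for $\frac43\le p\le4$. Córdoba [C] showed that a bump on an annulus of width $2^{-n}$ has norm $O(n^{1/4})$ on $L_4$, and Seeger [S] obtained endpoint and logarithmic refinements. These Bochner–Riesz type symbols are all continuous.

The same problem arises for Schur multipliers $S_M(A)=(M(x,y)A_{xy})$ on the Schatten classes $S_p$. The two settings are linked by the transference identity [NR, CS]
$$\|T_{\mathsf m}\|_{\mathrm{cb}(L_p(\mathbf R^d))}=\|S_M\|_{\mathrm{cb}(S_p(\mathbf R^d))},\qquad M(x,y)=\mathsf m(x-y),\tag{FS}$$
valid for bounded continuous $\mathsf m$. Conde-Alonso, González-Pérez, Parcet and Tablate [CGPT] proved that a Schur symbol may have a singularity of Mikhlin type on the diagonal. Parcet, de la Salle and Tablate [PST] proved that the indicator of a domain with curved boundary is never a multiplier for $p\ne2$. In connection with approximation properties of higher rank lattices, de la Salle asked whether curvature excludes every discontinuity [dlS, Questions 1.5, 1.6 and 1.8].

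**Problem (M. de la Salle).** *Let $d\ge2$. For some $p\neq2$:*

1. *Is there an $S_p$-bounded Schur multiplier $m(\langle x,y\rangle)$ on $\mathbf S^d$ with $m$ discontinuous in $(-1,1)$?*
2. *Is there a radial Fourier multiplier on $L_p(\mathbf R^d)$ which is discontinuous away from the origin?*
3. *Can an $L_p$-multiplier equal $\sin\log\log\big(1/|1-|\xi|^2|\big)$ near the unit sphere?*

He proved that the primitive of a radial symbol is smooth in Zygmund's sense. He also proved that a positive answer to the second question in dimension $d$ implies a form of the Kakeya conjecture in that dimension. The questions were left open even for $d=2$. The recent preprint [X] shows that the threshold $p=4$ of Lafforgue and de la Salle [LdlS] is sharp for lattices in $SL_3$. By [dlS, Theorem 1.4], this rules out certain moduli of continuity for zonal symbols. That conclusion does not itself give a discontinuous symbol, for which infinitely many oscillations of fixed size must be added without loss. We shall not use it.

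We answer the three questions affirmatively for $d=2$. Let $\mathcal A=\{\frac12\le|\tau|\le2\}$. For $m\in C^N(\mathbf R\setminus\{0\})$ and $n\ge1$, set
$$\operatorname{osc}_n(m)=\inf_{c\in\mathbf C}\|m(2^{-n}\cdot)-c\|_{C^N(\mathcal A)},$$
$$|||m|||_N=\|m\|_\infty+\sup_{R\ge1}R^{\frac14}\Big(\sum_{n\ge R}\operatorname{osc}_n(m)^{\frac43}\Big)^{\frac34}.$$
The same constant $c$ is used on both sides of $0$. The norm is finite when $m$ is bounded and $\operatorname{osc}_n(m)\lesssim1/n$. Since $\sum1/n$ diverges, such an $m$ need not have a limit at $0$.

Let $\Omega$ be a smooth surface. We call a smooth function $\Phi:\Omega\times\Omega\to\mathbf R$ *admissible* if, near each of its zeros, there are coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$ on the two factors in which
$$\Phi=\gamma P,\qquad P(x,y)=x_2+y_2+h(x_1,y_1).\tag{P}$$
Here $\gamma$ and $h$ are smooth, and neither $\gamma$ nor $\partial_{x_1}\partial_{y_1}h$ vanishes. The examples we need are $|x-y|^2-1$ on $\mathbf R^2$ and $\langle x,y\rangle$ on $\mathbf S^2$.

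**Theorem A.** *Let $\Phi$ be admissible and $\chi\in C_c^\infty(\Omega\times\Omega)$. If $m$ is supported in $[-\frac12,\frac12]$ and $\frac43\le p\le4$, then*
$$\big\|S_{\chi\, m(\Phi)}:S_p(\Omega)\to S_p(\Omega)\big\|_{\mathrm{cb}}\le C_{\chi,\Phi}\,|||m|||_9 .$$

We have not optimized the number of derivatives. The summability condition, however, is exact. Write $\mathcal T_m$ for the Fourier multiplier on $\mathbf R^2$ with symbol $m(|\xi|^2-1)$.

**Theorem B.** *Let $V\subset C^\infty(\mathcal A)$ be finite-dimensional. Assume that $m$ is supported in $[-\frac12,\frac12]$ and that $m(2^{-n}\cdot)|_{\mathcal A}\in V$ for all $n\geq 1$. Then, with constants depending only on $V$,*
$$\|\mathcal T_m\|_{L_4^{\mathrm{rad}}\to L_4^{\mathrm{rad}}}\approx\|\mathcal T_m\|_{L_4\to L_4}\approx\|\mathcal T_m\|_{\mathrm{cb}(L_4)}\approx|||m|||_9 .$$

The proof has a point of resemblance with [CGPT]. A Schur multiplier is read in two ways, once with the row index frozen and once with the column index frozen. Each reading gives only half of the required estimate. In [CGPT] the halves are a row and a column BMO bound. Here we freeze two row indices, or two column indices, in the quartic form $\|A\|_4^4$. This produces two order relations on kernels of four variables. Using one after the other, we show that Córdoba's loss $n^{1/4}$ disappears on average over $n$. This controls the part of the symbol where $\log(1/|\Phi|)\approx R$, uniformly in $R$.

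Most of the work lies in adding these parts over all dyadic $R$. We bound their interactions by the decrements of monotone quantities attached to a row filtration and a column filtration, and the decrements telescope. The geometric input is the scarcity of rectangles on a curved hypersurface, as in the classical $L_4$ arguments [C] and their matrix analogues [H]. Other borrowed devices are credited where they occur.

## 1. Auxiliary results

### 1.1. Schur multipliers and quartic forms

We use the following standard facts; see [LdlS, Section 1].

- The cb-norms of a Schur multiplier on $S_p$ and $S_{p'}$ agree, and they are nondecreasing for $p\ge2$. Uniform bounds pass to bounded a.e. limits of symbols.
- For a continuous symbol $M$, the cb-norm is the supremum of the norms of $S_M$ on matrices indexed by $X\times Y$. Here $X$ and $Y$ run over finite families of points, with repetitions allowed [LdlS, Theorem 1.19].

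A symbol $f(x)g(y)$ has norm at most $\|f\|_\infty\|g\|_\infty$. Hence a symbol with an absolutely convergent Fourier series is a multiplier.

Let $A,B$ be scalar matrices indexed by $X\times Y$. For a kernel $K(x,x',y,y')$, put
$$\omega_{A,B}(K)=\sum_{x,x',y,y'}K(x,x',y,y')\,A_{xy}\overline{A_{x'y}}\,B_{x'y'}\overline{B_{xy'}},\qquad\omega_A=\omega_{A,A}.$$
Thus $\omega_A(1)=\|A\|_4^4$. We call $K$ *$x$-positive* if it is positive semidefinite in $(x,x')$ for every fixed $(y,y')$. We write $K\precsim_xK'$ if $CK'-K$ is $x$-positive for a constant $C$. The terms *$y$-positive* and $\precsim_y$ are defined symmetrically. Let $[A\ B]$ be the matrix on $X\times(Y\sqcup Y)$ obtained by placing $A$ and $B$ side by side.

**Lemma 1.1.**

i) *If $K$ is $x$-positive, then $B\mapsto\omega_{A,B}(K)$ is a nonnegative Hermitian form, and $\omega_{A,B}(K)\le\omega_{[A\ B]}(K)$.*

ii) *If $K$ is $y$-positive, then $\omega_A(K)\ge0$ and $|\omega_{A,B}(K)|^2\le\omega_A(K)\,\omega_B(K)$.*

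iii) *If $w'(y,y')$ is positive semidefinite, then $\omega_A(ww')$ is nondecreasing in the real function $w(x,x')$ for the pointwise order. The same holds with the variables exchanged.*

**Proof.** For i), fix $(y,y')$ and test $K$ on the vector $(A_{xy}\overline{B_{xy'}})_x$. The form $\omega_{[A\ B]}(K)$ is a sum of four nonnegative terms, one of which is $\omega_{A,B}(K)$. For ii), fix $(x,x')$, pair the vectors $(A_{xy}\overline{A_{x'y}})_y$ and $(B_{xy}\overline{B_{x'y}})_y$, and use Cauchy–Schwarz. For iii), note that $ww'$ is $y$-positive when $w\ge0$. $\square$

### 1.2. Positive kernels on the line

Let $\theta(s)=(1-|s|)_+^2$. Its Fourier transform is $4(\xi-\sin\xi)/\xi^3\approx(1+\xi^2)^{-1}$. Hence $\theta(s)=\int e^{i\xi s}d\mu(\xi)$ for a probability measure $\mu$ with density comparable to $(1+\xi^2)^{-1}$. In the next lemma, $\precsim$ refers to positive semidefiniteness in $(s,s')$.

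**Lemma 1.2.**

i) *If $g\in C^1[0,1]$ is real and $|g'|\approx\rho$, then $\theta(g(s)-g(s'))\precsim e^{-|g(s)-g(s')|}\precsim e^{-\rho|s-s'|}$.*

ii) *If $0\le\rho\le1$, then $e^{-\rho|s-s'|}\precsim e^{-|s-s'|}$ on $[0,1]$.*

iii) *If $\phi$ is supported in $[-2,2]$, then $\phi(s)\overline{\phi(s')}\precsim\|\phi\|_{C^1}^2\,\theta(s-s')$.*

**Proof.** The kernels $\theta(s-s')$ and $e^{-|s-s'|}$ dominate each other, because their Fourier transforms are comparable. For a finitely supported complex measure $\nu$ and $\rho>0$, Plancherel's theorem gives
$$\iint e^{-\rho|s-s'|}d\nu(s)\,d\bar\nu(s')=\sup\Big\{\Big|\int G\,d\nu\Big|^2:\ \int_{\mathbf R}\rho|G|^2+\rho^{-1}|G'|^2\le2\Big\}.$$
This yields iii). For i), extend $g$ affinely to $\mathbf R$ and compose the test functions with $g$. For ii), the test functions satisfy $\|G\|_\infty\le1$ and $\|G'\|_2^2\le2$, so it suffices to multiply them by a cutoff equal to $1$ on $[0,1]$. The case $\rho=0$ follows by passing to the limit. $\square$

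### 1.3. Blocks

Let $R\ge2$ be a power of two. An *$R$-block* is a function supported in $\{2^{-6R}\le|\tau|\le2^{-2R}\}$ which has the form
$$m(\tau)=\sum_{n=R}^{7R}\phi_n(2^n\tau),\qquad\operatorname{supp}\phi_n\subset[-2,2],\qquad\|\phi_n\|_{C^4}\le a_n,\qquad\sum_na_n^{\frac43}\le R^{-\frac13}.\tag{1.1}$$
Hölder's inequality gives $\sum a_n\le2$. Therefore $\|m^{(k)}\|_\infty\le2^{7kR+1}$ for $0\le k\le4$.

Fix a smooth $\zeta\geq 0$ supported in $[2,6]$ with $\sum_{i\in\mathbf Z}\zeta(2^{-i}s)=1$ for $s>0$. Put $\zeta_R(\tau)=\zeta(R^{-1}\log_2(1/|\tau|))$. Fix also a smooth even $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\psi=\varphi-\varphi(2\,\cdot)$. By the Leibniz rule, $|||\cdot|||_N$ is submultiplicative up to a constant. Moreover $|||\zeta_R|||_N\lesssim1$, since $\operatorname{osc}_n(\zeta_R)$ is $O(1/R)$ and vanishes for $n>6R+1$.

**Lemma 1.3.** *Let $m$ vanish near $0$ and be supported in $[-\tau_0,\tau_0]$, with $\tau_0\le2^{-12}$. Then $m=C|||m|||_4\sum_Rm_R$, where $m_R$ is an $R$-block and $R$ runs over finitely many powers of two with $6R\ge\log_2(1/\tau_0)$.*

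**Proof.** Let $f=m\zeta_R$, and let $c_n$ attain the infimum defining $\operatorname{osc}_n(f)$. Both vanish unless $2R-1\le n\le6R+1$. Consecutive shells $2^{-n}\mathcal A$ overlap, so $|c_n-c_{n-1}|\le\operatorname{osc}_n(f)+\operatorname{osc}_{n-1}(f)$. Summation by parts gives
$$f=\sum_n(f-c_n)\,\psi(2^n\cdot)+\sum_n(c_n-c_{n-1})\,\varphi(2^n\cdot).$$
Since $|||f|||_4\lesssim|||m|||_4$, this is (1.1) up to the stated factor. $\square$

From now on $P$ is as in (P), with $h$ smooth and $\partial_{x_1}\partial_{y_1}h\neq0$ on a neighborhood of $[0,1]^2$. The families $X,Y$ lie in $[0,1]^2$, and constants may depend on $h$. Set
$$\square P=P(x,y)-P(x',y)+P(x',y')-P(x,y'),\qquad\Theta_n=\theta(2^n\square P),$$
$$u=|x_1-x_1'|,\qquad v=|y_1-y_1'|.$$
Then $|\square P|\approx uv$. For fixed $(y,y')$, the function
$$g(x_1)=2^n\big(P(x,y)-P(x,y')\big)\tag{1.2}$$
depends only on $x_1$. It satisfies $|g'|\approx2^nv$ and $\Theta_n=\theta(g(x_1)-g(x_1'))$. By Lemma 1.2,
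$$0\precsim_x\Theta_n\precsim_xe^{-2^nuv}.\tag{1.3}$$
Let $U_\lambda$ be the Schur multiplier with symbol $e^{i\lambda P}$. For every kernel $K$,
$$\int\omega_{U_{2^n\xi}A}(K)\,d\mu(\xi)=\omega_A(K\Theta_n).\tag{1.4}$$

**Lemma 1.4.** *If $m$ is an $R$-block, then $\|S_{m(P)}A\|_4\lesssim\|A\|_4$, uniformly in $R$.*

**Proof.** Freeze the columns $(y,y')$. By (1.3) and Lemma 1.2, $\Theta_n\precsim_xe^{-u}$ if $2^nv<1$, and $\Theta_n\precsim_xe^{-2^lu}$ if $2^l\le2^nv<2^{l+1}$. Each $l$ comes from at most one $n$, so
$$\sum_{n=R}^{7R}\Theta_n\precsim_xR\,e^{-u}+\sum_{l=0}^{7R}e^{-2^lu}.$$
Now freeze the rows $(x,x')$. The right side becomes a constant of size $O(R)$. Lemma 1.1 therefore gives $\sum_n\omega_A(\Theta_n)\lesssim R\|A\|_4^4$.

We have $|\widehat\phi_n(\xi)|\lesssim a_n(1+\xi^2)^{-1}$. Fourier inversion, (1.4) and Hölder's inequality yield
$$\|S_{m(P)}A\|_4\lesssim\sum_na_n\int\|U_{2^n\xi}A\|_4\,d\mu(\xi)\le\sum_na_n\,\om_A(\Theta_n)^{\frac14}\lesssim R^{-\frac14}R^{\frac14}\|A\|_4,$$
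where $\om_A$ stands for $\omega_A$. $\square$

## 2. Multipliers with a curved singularity

This section contains the proof of Theorem A, in six steps. It suffices to treat $p=4$.

**1) Reduction to sparse sums of blocks.** The functions $m\,(1-\sum_{R\ge2^J}\zeta_R)$ vanish near $0$, converge to $m$ as $J\to\infty$, and have norms $O(|||m|||_9)$. Since $\{\Phi=0\}$ is a null set, we may assume that $m$ vanishes near $0$. The part of the symbol where $|\Phi|$ exceeds a fixed constant is compactly supported, with $C^9$-norm $O(|||m|||_9)$, so it is a multiplier. We may therefore assume that $m$ is supported in a small fixed interval. By a partition of unity and rescaling, we may also assume that $\chi$ is supported inside a coordinate cube $[0,1]^2\times[0,1]^2$ on which (P) holds.

For fixed $\tau$, expand in Fourier series:
$$\chi(x,y)\,m(\gamma(x,y)\tau)=\sum_{\kappa\in\mathbf Z^4}m^\kappa(\tau)\,e^{2\pi i\langle\kappa,(x,y)\rangle}.$$
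Derivatives of the left side in $(x,y)$ of order five are bounded combinations of the functions $((\tau\partial_\tau)^lm)(\gamma\tau)$ with $l\le5$. Dilations by factors of modulus comparable to $1$ preserve $|||\cdot|||_4$ up to constants. Hence $|||m^\kappa|||_4\lesssim(1+|\kappa|)^{-5}|||m|||_9$, and it is enough to consider symbols $m(P)$ with $|||m|||_4\le1$.

Apply Lemma 1.3 and sort the blocks by $\log_2R$ modulo $8$. We are left with a finite sum $\sum_{j\ge1}m_j(P)$, where $m_j$ is an $R_j$-block and
$$R_j=2^{8j}R_0.$$
We may take $R_0$ as large as we wish in terms of $h$. The goal is an $S_4$-bound independent of the number of blocks and of the finite families $X,Y$.

**2) Row and column filtrations.** Put $\delta_0=1$ and $\delta_j=2^{-R_j/4}$ for $j\ge1$, so that $\delta_{j+1}=2^{-64R_j}$. We use the random grids of Nazarov, Treil and Volberg [NTV]. Choose $z$ uniformly in $[0,1]^2$. Call a point *good* if, for every $j\ge1$, it lies at distance at least $\delta_j^2$ from the lines of the grid $z+\delta_j\mathbf Z^2$. All points are good with the same probability $q\ge1-4\sum_{j\geq 1}\delta_j\ge\frac12$.

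Take independent grids for $X$ and $Y$. The restriction of $A$ to good rows and good columns then has expectation $q^2A$. So we may fix the grids and assume that all points are good.

The squares of side $\delta_j$ divide $X$ and $Y$ into *cells of level $j$*. Level $0$ is the trivial partition. Let $\mathsf r(x,x')\in\{0,1,\dots,\infty\}$ be the last level at which $x$ and $x'$ share a cell, and define $\mathsf c(y,y')$ in the same way. Goodness and the form of $P$ give
$$\mathsf r<j\ \Longrightarrow\ |x-x'|\ge\delta_j^2,\qquad\quad|x-x'|\lesssim|x_1-x_1'|+|P(x,y)|+|P(x',y)|,\tag{2.1}$$
and likewise for $y,y'$.

Choose one point in each cell, and let $\pi_j$ send a point to the representative of its level $j$ cell. Define
$$P_j(x,y)=P(\pi_{j+1}x,\pi_{j+1}y),\qquad M_j=m_j(P_j),\qquad M=\sum_jM_j.$$
The function $m_j(P)$ has a periodic extension $F$ with $\sum_\kappa|\kappa||\widehat F(\kappa)|\lesssim\|F\|_{C^4}\lesssim2^{28R_j}$. Hence $m_j(P)-M_j$ has multiplier norm $O(2^{28R_j}\delta_{j+1})$. This is summable, so it remains to bound $S_M$.

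Let $I_0=X\times Y$. For $j\geq 1$ let $I_j=\{(x,y):|P(\pi_jx,\pi_jy)|\le C_0\delta_j\}$, where $C_0$ is a large multiple of the Lipschitz constant of $P$. For large $R_0$ we have:

- **(a)** The sets $I_j$ decrease. Each is a union of products of level $j$ cells, and $|P|\lesssim\delta_j$ on $I_j$.
- **(b)** $M_j$ is constant on products of level $j+1$ cells, $|M_j|\le2$, and $\operatorname{supp}M_j\subset I_j\setminus I_{j+1}$.
- **(c)** If $\{x,x'\}\times\{y,y'\}\subset\bigcup_{i\ge j}\operatorname{supp}M_i$, then $\mathsf r\ge j$ or $\mathsf c\ge j$.

Properties (a) and (b) follow from $\delta_{j+1}\ll2^{-6R_j}$ and $2^{-2R_j}\ll\delta_j$. In (c) we have $|x_1-x_1'||y_1-y_1'|\approx|\square P|\lesssim2^{-2R_j}$. One of the two factors is therefore $O(\delta_j^4)$, and (2.1) applies.

Let $A^j$ be the matrix obtained from $A$ by deleting the entries outside $I_j$. We shall also use the norms
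$$N_j(A)=\omega_A(1_{\mathsf c\ge j})^{\frac14}=\Big(\sum_Q\|A1_Q\|_4^4\Big)^{\frac14},$$
where $Q$ runs over the level $j$ cells of $Y$. They decrease with $j$. If $|F|\le1$, $F(x,\cdot)$ is constant on level $j$ cells, and $w(x,x')\ge0$, then
$$\omega_{S_FA}(w1_{\mathsf c\ge j})\le\omega_A(w1_{\mathsf c\ge j}).\tag{2.2}$$
Indeed, the kernel $w1_{\mathsf c\ge j}(1-|F(x,y)F(x',y)|^2)$ is $y$-positive.

*Convention.* In expressions attached to a level $j$, the quantities $u,v,g,\Theta_n$ and $U_\lambda$ are evaluated at the images of the points under $\pi_{j+1}$. Thus $u=0$ when $\mathsf r>j$, and $v=0$ when $\mathsf c>j$. The results of Section 1 remain valid, and Lemma 1.4 applies to $M_j$.

**3) Summable defects.** Set $\alpha(k,j)=\omega_{A^j}(1_{\mathsf r\ge k}1_{\mathsf c\ge j})$. By Lemma 1.1 iii) and (2.2), it is nonincreasing in both indices and lies in $[0,\|A\|_4^4]$. For $0\le k<j$, define
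$$\Delta_{kj}(A)=\alpha(k,j)-\alpha(j+1,j+1),\qquad\Delta_j(A)=\omega_{A^j}(1_{\mathsf c=j}e^{-u})+\sum_{k<j}2^{k-j}\Delta_{kj}(A).$$

**Lemma 2.1.** *We have $\sum_j\Delta_j(A)\lesssim\|A\|_4^4$. Moreover, let $w,w'$ be positive semidefinite kernels on $X,Y$ with $1_{\mathsf r>j}\le w\le1_{\mathsf r\ge k}$ and $1_{\mathsf c>j}\le w'\le1_{\mathsf c\ge j}$. Then*
$$\omega_{A^j}(w1_{\mathsf c=j})\le\Delta_{kj}(A),\qquad\omega_{A^j}(1_{k\le\mathsf r\le j}w')\le\Delta_{kj}(A).\tag{2.3}$$

**Proof.** By Lemma 1.1 iii) and (2.2), all the numbers $\omega_{A^j}(ww')$ lie between $\alpha(j+1,j+1)$ and $\alpha(k,j)$. Each left side in (2.3) is a difference of two such numbers.

Fix $s\ge1$ and put $f(j)=\alpha(j-s,j)$. Then $\Delta_{j-s,j}(A)\le f(j)-f(j+s+1)$. Hence $\sum_j\Delta_{j-s,j}(A)\le(s+1)\|A\|_4^4$, which is summable against $2^{-s}$.

Finally, let $w_0=e^{-|x_1-x_1'|}$, evaluated at the original points. Since $|e^{-u}-w_0|\le2\delta_{j+1}$, the same monotonicity gives
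$$\omega_{A^j}(1_{\mathsf c=j}e^{-u})\le\omega_{A^j}(w_01_{\mathsf c\ge j})-\omega_{A^{j+1}}(w_01_{\mathsf c\ge j+1})+4\delta_{j+1}\|A\|_4^4.$$
The sum over $j$ telescopes. $\square$

We next compare $\Theta_n$ with kernels to which (2.3) applies. Fix $j\geq 1$. For $0\le k<j$ and $0\le n\le8R_j$, set
$$\sigma_k(t)=e^{-\delta_{k+2}^3t}-e^{-\delta_kt},\qquad K_{kn}=\sigma_k(2^nv)\,e^{-2^nuv}\,1_{\mathsf r\ge k}1_{\mathsf c\ge j}.$$
These kernels are $x$-positive, and they vanish when $\mathsf c>j$.

**Lemma 2.2.** *On the rows $x,x'$ with $(x,y),(x',y)\in I_j$, we have*
$$1_{\mathsf c=j}\Theta_n\precsim_x1_{\mathsf c=j}e^{-u}+\sum_{k<j}K_{kn}.\tag{2.4}$$
*There is also a positive semidefinite kernel $w_k$ on $X$, with $1_{\mathsf r>j}\le w_k\le1_{\mathsf r\ge k}$, such that*
$$\sum_nK_{kn}\precsim_xR_k\,w_k1_{\mathsf c=j}.\tag{2.5}$$

**Proof.** Fix $(y,y')$ with $\mathsf c=j$. If $2^nv<1$, then $\Theta_n\precsim_xe^{-u}$. Otherwise let $k<j$ be maximal with $\delta_k^{-3}\le2^nv$. Then $2^nv\le\delta_{k+2}^{-3}$; for $k=j-1$ this uses $n\le8R_j$. Hence $\sigma_k(2^nv)\gtrsim1$.

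Where $\Theta_n\ne0$ we have $u\lesssim\delta_k^3$. For $k\ge1$, (2.1) then gives $|x-x'|\lesssim\delta_k^3+\delta_j\ll\delta_k^2$, and so $\mathsf r\ge k$. For $k=0$ this is automatic. By (1.3) and the Schur product theorem,
$$\Theta_n=\Theta_n1_{\mathsf r\ge k}\precsim_xe^{-2^nuv}1_{\mathsf r\ge k}\precsim_xK_{kn}.$$

For (2.5), let $s_l$ be the maximum of $\sigma_k$ on $[2^l,2^{l+1}]$, for $l\in\mathbf Z$. Since $\sigma_k(t)\le\min(t,e^{-\delta_{k+2}^3t})$, we have $\sum_ls_l\lesssim R_k$. Lemma 1.2 i) gives
$$\sum_nK_{kn}\precsim_x1_{\mathsf c=j}\sum_ls_l\,e^{-2^lu}1_{\mathsf r\ge k}.$$
Take $w_k$ to be the last sum divided by $\sum_ls_l$. $\square$

Combining the two lemmas, we obtain
$$\frac1{R_j}\sum_{n\le8R_j}\omega_{A^j}(1_{\mathsf c=j}\Theta_n)\lesssim\Delta_j(A).\tag{2.6}$$

**4) Diagonal terms.** We claim that
$$\sum_j\|S_{M_j}A\|_4^4\lesssim\|A\|_4^4.\tag{2.7}$$
By (c), the form associated with $S_{M_j}A$ is supported where $1=1_{\mathsf r\ge j}+1_{\mathsf c\ge j}-1_{\mathsf r\ge j}1_{\mathsf c\ge j}$. It is nonnegative on $1_{\mathsf r\ge j}1_{\mathsf c\ge j}$. Our setting is invariant under transposition, so it suffices to bound $\sum_jN_j(S_{M_j}A)^4$. We use uniform convexity, in the manner of Pisier's martingale cotype argument [Pi].

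Define
$$F_j=\frac1{R_j}\sum_{7R_j\le n<8R_j}\theta(2^nP_j),\qquad A'=S_{F_j}A^j.$$
The symbol $F_j$ vanishes on $\operatorname{supp}M_j$. Applying Lemma 1.4 on each cell of columns, we get
$$N_j(S_{M_j}A)=N_j\big(S_{M_j}(A^j-A')\big)\lesssim N_j(A^j-A').$$
Since $\Theta_n=1$ when $\mathsf c>j$, Jensen's inequality, (1.4) and (2.6) give
$$N_j(A')^4\le\omega_{A^j}(1_{\mathsf c>j})+C\Delta_j(A)\le\alpha(0,j)+C\Delta_j(A).$$
On $I_{j+1}$ we have $|1-F_j|\le\eta_j:=C2^{8R_j}\delta_{j+1}$. Hence (2.2) yields
$$N_j\Big(\frac{A^j+A'}2\Big)\ge N_{j+1}\Big(\frac{A^j+A'}2\Big)\ge(1-\eta_j)\,\alpha(0,j+1)^{\frac14}.$$
The Clarkson–McCarthy inequality [McC] states that
$$\Big\|\frac{G+G'}2\Big\|_4^4+\Big\|\frac{G-G'}2\Big\|_4^4\le\frac{\|G\|_4^4+\|G'\|_4^4}2.$$
Summing over cells, it also holds for $N_j$. Since $N_j(A^j)^4=\alpha(0,j)$, we deduce
$$N_j(A^j-A')^4\lesssim\alpha(0,j)-\alpha(0,j+1)+\Delta_j(A)+\eta_j\|A\|_4^4.$$
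Summation over $j$ proves (2.7).

**5) Mixed terms.** Let $Z_i$ be any matrices supported in $\operatorname{supp}M_i$. Put $B=\sum Z_i$. For signs $\varepsilon_i$, put $B_\varepsilon=\sum\varepsilon_iZ_i$, and let $\mathcal M=\max_\varepsilon\|B_\varepsilon\|_4$. By (b), $B^j=\sum_{i\ge j}Z_i$. We claim that
$$\sum_j\omega_{S_{M_j}A,\,B^{j+1}}(W_j1_{\mathsf c=j})\lesssim\|A\|_4^2\,\mathcal M^2\qquad\text{for }W_j=1,\ \ 1_{\mathsf r>j}\ \text{ or }\ 1_{\mathsf r\ge j}.\tag{2.8}$$
By separate homogeneity we may assume that $\|A\|_4=\mathcal M=1$. Let
$$D_{kj}=\Delta_{kj}(A)+\Delta_{kj}(B)+\Delta_{kj}([A\ B])+\mathbf E_\varepsilon\Delta_{kj}([A\ B_\varepsilon]),$$
and define $D_j$ from $\Delta_j$ in the same way. Then $\sum_jD_j\lesssim1$.

Fix $j$ and write $\widetilde\omega=\omega_{A^j,B^{j+1}}$. If $K$ is $x$-positive, Lemma 1.1 i) and the identity $B^{j+1}=B^j-Z_j$ give
$$\widetilde\omega(K)\le2\omega_{A^j,B^j}(K)+2\omega_{A^j,Z_j}(K)\le2\omega_{A^j,B^j}(K)+2\mathbf E_\varepsilon\,\omega_{A^j,B_\varepsilon^j}(K).$$
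Consequently, for $w$ as in Lemma 2.1,
$$\widetilde\omega(w1_{\mathsf c=j})\lesssim D_{kj},\qquad\widetilde\omega(1_{\mathsf c=j}e^{-u})\lesssim D_j.\tag{2.9}$$

To reach the exponent $\frac43$, we need a quadratic version of (2.6):
$$\frac1{R_j}\sum_{n\le8R_j}\widetilde\omega(1_{\mathsf c=j}\Theta_n)^2\lesssim D_j^2.\tag{2.10}$$
Fix $k<j$, and put $\beta_n=\widetilde\omega(K_{kn})$ and $\beta_n'=\omega_{A^j}(K_{kn})$. Both are nonnegative. By (2.3), (2.5) and (2.9),
$$\sum_n(\beta_n+\beta_n')\lesssim R_kD_{kj}.\tag{2.11}$$
We now pass to the other order. Write $K_{kn}=K^0+K^+-K^-$, where $K^0=\sigma_k(2^nv)1_{\mathsf r>j}1_{\mathsf c=j}$ and
$$K^+=e^{-2^n(u+\delta_{k+2}^3)v}\,1_{k\le\mathsf r\le j}1_{\mathsf c\ge j},\qquad K^-=e^{-2^n(u+\delta_k)v}\,1_{k\le\mathsf r\le j}1_{\mathsf c\ge j}.$$
The kernel $K^0$ is $x$-positive, and $\widetilde\omega(K^0)\lesssim D_{kj}$ by (2.9). The kernels $K^\pm$ are $y$-positive.

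On the support of $\omega_{B^{j+1}}$, property (c) shows that $\mathsf r\le j$ forces $\mathsf c>j$. By (2.2) and (2.3),
$$\omega_{B^{j+1}}(K^\pm)=\omega_{B^{j+1}}(1_{k\le\mathsf r\le j}1_{\mathsf c>j})\le D_{kj}.$$
When $\mathsf r\ge k$ we have $u\le\delta_k$. Lemma 1.2 i) then gives $K^-\precsim_y1_{k\le\mathsf r\le j}\,e^{-2^n\delta_kv}1_{\mathsf c\ge j}$. By (2.3),
$$\omega_{A^j}(K^-)\lesssim D_{kj},\qquad\omega_{A^j}(K^+)\le\beta_n'+\omega_{A^j}(K^-)\lesssim\beta_n'+D_{kj}.$$
Lemma 1.1 ii) now yields $\beta_n\lesssim D_{kj}+(D_{kj}\beta_n')^{1/2}$. Multiplying by $\beta_n$ and absorbing, we get $\beta_n^2\lesssim D_{kj}(\beta_n+\beta_n')$. With (2.11), this gives $\sum_n\beta_n^2\lesssim R_kD_{kj}^2$. Since $(R_k/R_j)^{1/2}\le2^{k-j}$, estimate (2.10) follows from (2.4), (2.9) and Minkowski's inequality.

We turn to (2.8) with $W_j=1$. Fix $(y,y')$ with $\mathsf c=j$. Only rows with $(x,y')\in I_{j+1}$ contribute. On these rows,
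$$M_j(x,y)=m_j\big(P_j(x,y)-P_j(x,y')\big)+\mathcal E(x),\qquad|\mathcal E|\lesssim2^{7R_j}\delta_{j+1}.$$
These rows lie within $O(\delta_{j+1})$ of a Lipschitz graph, so they occupy $O(\delta_{j+1}^{-1})$ cells of level $j+1$. The function $\mathcal E$ is constant on each such cell. By Cauchy–Schwarz,
$$\mathcal E(x)\overline{\mathcal E(x')}\precsim_x2^{14R_j}\delta_{j+1}1_{\mathsf r>j}\precsim_x1_{\mathsf r>j}.$$
The main term equals $\sum_n\phi_n(g)$, with $\phi_n$ as in (1.1) and $g$ as in (1.2). By Lemma 1.2 iii), its $n$-th summand produces a kernel dominated by $a_n^2\Theta_n$. The triangle inequality, Hölder's inequality, (2.9) and (2.10) give
$$\omega_{S_{M_j}A,\,B^{j+1}}(1_{\mathsf c=j})^{\frac12}\lesssim\sum_na_n\,\widetilde\omega(1_{\mathsf c=j}\Theta_n)^{\frac12}+D_{j-1,j}^{\frac12}\lesssim D_j^{\frac12}.$$
This settles the case $W_j=1$.

For $W_j=1_{\mathsf r>j}$, we have $M_j(x,y)=M_j(x',y)$ on the support of $W_j$. The $j$-th term is thus at most $4\,\widetilde\omega(1_{\mathsf r>j}1_{\mathsf c=j})\lesssim D_j$.

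For $W_j=1_{\mathsf r\ge j}$, it remains to consider $1_{\mathsf r=j}1_{\mathsf c=j}$. By (a) and (b), pairs with $\mathsf c>j$ contribute nothing. So we may use the $y$-positive kernel $1_{\mathsf r=j}1_{\mathsf c\ge j}$ instead. Lemma 1.1, together with (c), (2.2) and (2.3) as above, bounds this term by $\|S_{M_j}A\|_4^2D_{j-1,j}^{1/2}$. This is summable by (2.7) and Cauchy–Schwarz, and (2.8) is proved.

**6) Conclusion.** Take $Z_i=S_{M_i}A$, so that $B=S_MA$. Write $M_{>j}=\sum_{i>j}M_i$ and $M_0=0$. When $\mathsf c(y,y')=j$, properties (a) and (b) give
$$M(x,y)\overline{M(x,y')}=L_1+L_2+L_3+H,$$
where
$$L_1=\sum_{i<j}|M_i(x,y)|^2,\qquad L_2=M_j(x,y)\overline{M_j(x,y')},\qquad H=M_{>j}(x,y)\overline{M_{>j}(x,y')},$$
$$L_3=M_j(x,y)\overline{M_{>j}(x,y')}+M_{>j}(x,y)\overline{M_j(x,y')}.$$
When $\mathsf c=\infty$, only $L_1$ is present.

Let $W$ be one of the kernels $1$, $1_{\mathsf r>\mathsf c}$ and $1_{\mathsf r\ge\mathsf c}$. Then $W$ is $x$-positive and $1-W$ is $y$-positive, so $0\le\omega_A(W)\le\|A\|_4^4$. Consider the seminorms
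$$\|F\|_W^2=\omega_A\big(W\,F(x,y,y')\overline{F(x',y,y')}\big).$$
Lemma 1.1 and (2.7) give $\|L_2\|_W^2\le\sum_j\|Z_j\|_4^4\lesssim\|A\|_4^4$. The two terms of $L_3$ have the same seminorm, so (2.8) gives $\|L_3\|_W\lesssim\|A\|_4\mathcal M$. When $\mathsf r\ge\mathsf c$, the function $L_1$ takes the same value at $x$ and $x'$. As $0\le L_1\le4$, we get $\|L_1\|_W\le4\|A\|_4^2$ for the last two choices of $W$.

For $W=1$ we use Garsia's argument for potentials [G]. Let $E_i$ be the block diagonal projection associated with the level $i$ cells of $Y$, and let $b_i=E_{i+1}(Z_i^*Z_i)$. Then $\|L_1\|_{W}=\|\sum_ib_i\|_2$. For $i\le k$, the multiplier $S_{M_i}$ acts on each level $k+1$ cell of columns by left multiplication with a diagonal matrix. Since $\sum_i|M_i|^2\le4$, it follows that $E_{k+1}(\sum_{i\le k}b_i)\le4E_{k+1}(A^*A)$. Therefore
$$\Big\|\sum_ib_i\Big\|_2^2\le2\sum_k\operatorname{tr}\Big(b_k\,E_{k+1}\sum_{i\le k}b_i\Big)\le8\operatorname{tr}\Big(A^*A\sum_kb_k\Big),$$
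and $\|\sum_ib_i\|_2\le8\|A\|_4^2$.

It remains to deal with $H$. By (c), $H(x,y,y')\overline{H(x',y,y')}$ vanishes unless $\mathsf r>\mathsf c$. The three seminorms of $H$ therefore coincide. Two applications of the triangle inequality give, for each $W$,
$$\|B\|_4^2\le\omega_B(W)^{\frac12}+C\big(\|A\|_4^2+\|A\|_4\mathcal M\big).$$
We use this with $W=1_{\mathsf r>\mathsf c}$. By transposition it also holds with $W=1_{\mathsf c\ge\mathsf r}$. These two kernels add up to $1$, so one of them satisfies $\omega_B(W)\le\frac12\|B\|_4^4$. Hence
$$\|B\|_4^2\lesssim\|A\|_4^2+\|A\|_4\mathcal M.$$
Changing the signs of the blocks preserves the hypotheses and the value of $\mathcal M$. Thus $\mathcal M^2\lesssim\|A\|_4^2+\|A\|_4\mathcal M$. As in Cotlar's proof for the Hilbert transform, this quadratic inequality gives $\mathcal M\lesssim\|A\|_4$. Theorem A is proved. $\square$

## 3. Applications and discussion

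### 3.1. Radial and zonal multipliers

**Corollary 3.1.** *Let $m$ be supported in $[-\frac12,\frac12]$ and let $\frac43\le p\le4$. Then*
$$\|\mathcal T_m\|_{\mathrm{cb}(L_p(\mathbf R^2))}+\|S_{m(\langle x,y\rangle)}\|_{\mathrm{cb}(S_p(\mathbf S^2))}\lesssim|||m|||_9.$$

**Proof.** After a rotation, a pair of orthogonal unit vectors becomes $(e_1,e_3)$. Parametrize nearby points by the rays through $(1,x_1,x_2)$ and $(y_2,y_1,1)$. The inner product is then a smooth positive multiple of $x_2+y_2+x_1y_1$. So it is admissible, and Theorem A applies with $\chi=1$.

In the plane, rotate so that $x-y$ is near $(0,1)$, and reverse the sign of $y_2$. With $h=-\sqrt{1-(x_1-y_1)^2}$ we have
$$|x-y|^2-1=(x_2+y_2-h)(x_2+y_2+h),$$
so this function is admissible too. Divide $\mathbf R^2$ into unit squares. The symbol $m(|x-y|^2-1)$ is supported on a bounded number of block diagonals. The projection on each block diagonal is completely contractive, and along it the symbols of the blocks are translates of one another. Theorem A therefore bounds the whole Schur multiplier. Apply (FS) to the continuous truncations from Step 1 and pass to the limit. $\square$

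**Corollary 3.2.** *The three questions in the Problem have positive answers for $d=2$ and every $\frac43\le p\le4$. A radial $L_p(\mathbf R^2)$-multiplier which is discontinuous away from the origin exists exactly for these $p$.*

**Proof.** Take $m(\tau)=\varphi(8\tau)\sin\log\log(1/|\tau|)$, for which $\operatorname{osc}_n(m)\lesssim1/n$. Its discontinuity cannot be removed by a change on a null set.

The converse is classical. By duality let $p<\frac43$, and multiply the symbol by a smooth radial cutoff. The kernel then lies in $L_p$. The symbol at radius $t$ is the integral of the kernel against the Bessel function $J_0(t|\cdot|)$. Since $p'>4$, this function depends continuously on $t>0$ in $L_{p'}$. $\square$

In particular, the range of $p$ in Theorem A is optimal.

### 3.2. Necessity of the condition

Radial test functions give the reverse estimate. They were used by Kenig and Tomas [KT] for the disc at the same exponent.

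**Proposition 3.3.** *Let $m$ be bounded and let $\varrho\in C_c^\infty(-2,2)$ have mean zero. Put $t_n=\int m(2^{-n}\tau)\varrho(\tau)\,d\tau$. Then*
$$\|m\|_{L_\infty(-1,\infty)}+\sup_{R\ge2}R^{\frac14}\Big(\sum_{n\ge R}|t_n|^{\frac43}\Big)^{\frac34}\le C_\varrho\,\|\mathcal T_m\|_{L_4^{\mathrm{rad}}\to L_4^{\mathrm{rad}}}.$$

**Proof.** Call the norm on the right $\mathsf N$. Averaging over rotations is a contractive projection on every $L_p$. So duality and interpolation give $\|m\|_{L_\infty(-1,\infty)}\le\mathsf N$. For $n\ge2$ and $z\in\mathbf R^2$, define
$$f_n(z)=\int\varrho(\tau)\,J_0\big(|z|\sqrt{1+2^{-n}\tau}\big)\,d\tau.$$
Then $\mathcal T_mf_n$ is obtained by inserting the factor $m(2^{-n}\tau)$.

Recall that $J_0'=-J_1$, that $(sJ_1(s))'=sJ_0(s)$, and that both functions are $O(s^{-1/2})$. We use the cancellation of $\varrho$ when $|z|\le2^n$, and integrate by parts otherwise. This gives
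$$|f_n(z)|\lesssim|z|^{-\frac12}\min\big(2^{-n}|z|,\,2^n|z|^{-1}\big).$$
Integrating over dyadic annuli, we obtain $\|\sum_n\lambda_nf_n\|_4\lesssim\|\lambda\|_{\ell_4}$. Moreover,
$$\mathcal T_mf_n(z)=t_nJ_0(|z|)+O\big(\mathsf N\,2^{-n}|z|^{\frac12}\big).$$
In $L_4(\{|z|\le2^R\})$, the norm of $J_0(|\cdot|)$ is comparable to $R^{1/4}$, and that of the error is $O(\mathsf N2^{R-n})$. Hence, for finitely supported $(\lambda_n)_{n\geq R}$,
$$R^{\frac14}\Big|\sum_{n\ge R}\lambda_nt_n\Big|\lesssim\mathsf N\,\|\lambda\|_{\ell_4}.$$
The result follows by duality. $\square$

**Proof of Theorem B.** Mean-zero test functions supported inside $\mathcal A$ separate the points of the finite-dimensional space $(V+\mathbf C)/\mathbf C$. So finitely many of them control $\operatorname{osc}_n(m)$, uniformly in $n$. Also $\operatorname{osc}_1(m)\lesssim\|m\|_\infty$, by equivalence of norms on $V$. Proposition 3.3 thus bounds $|||m|||_9$ by the norm on $L_4^{\mathrm{rad}}$. Corollary 3.1 closes the chain of inequalities. $\square$

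**Remark 3.4.** Theorem B applies to every symbol of the form $m(\tau)=\sum_{n\ge2}c_n^\pm\psi(2^n\tau)$ for $\pm\tau>0$. For these, $\mathcal T_m$ is bounded on $L_4$ if and only if the coefficients are bounded and
$$\sum_{n\ge R}\Big(|c_{n+1}^+-c_n^+|^{\frac43}+|c_n^+-c_n^-|^{\frac43}\Big)=O\big(R^{-\frac13}\big).$$

**Remark 3.5.** The double logarithm is the critical speed of oscillation. For $s>0$, let $m(\tau)=\varphi(8\tau)\exp\big(i(\log\log(1/|\tau|))^s\big)$. Then $\mathcal T_m$ is bounded on $L_4$ if and only if $s\le1$. Sufficiency is Corollary 3.1. For necessity, choose $\varrho$ supported in $\mathcal A$ with $\int\varrho(\tau)\log|\tau|\,d\tau\ne0$. Taylor's formula gives $|t_n|\approx(\log n)^{s-1}/n$ for large $n$, and Proposition 3.3 applies.

### 3.3. A Littlewood–Paley theorem at the circle

For $j\ge0$, let $\Pi_j=\mathcal T_{\zeta_{2^j}}$. It localizes to frequencies whose distance to the unit circle has logarithm comparable to $-2^j$. Let $\Pi_{-1}=\mathrm{id}-\sum_{j\ge0}\Pi_j$.

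**Corollary 3.6.** *If $\frac43\le p\le4$, then*
$$\|f\|_{L_p(\mathbf R^2)}\approx\Big\|\Big(\sum_{j\ge-1}|\Pi_jf|^2\Big)^{\frac12}\Big\|_{L_p(\mathbf R^2)}.$$

**Proof.** The symbols $\sum_j\pm\zeta_{2^j}$ satisfy $\operatorname{osc}_n\lesssim1/n$, uniformly in the signs. Corollary 3.1 and Khintchine's inequality bound the square function. The reverse inequality follows by duality, since $\Pi_i\Pi_j=0$ for $|i-j|\ge2$. $\square$

### 3.4. What remains open

The Problem remains open for $d\ge3$. Our argument rests on the estimate $|\square P|\approx uv$, which is specific to curves. We have also not treated arbitrary curved hypersurfaces in a product of two surfaces. The form (P) imposes a local one-parameter symmetry, which we used in (1.2).
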